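\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\TT}{\mathbb T}\newcommand{\bG}{\mathbf G}\newcommand{\bR}{\mathbf R}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
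\newcommand{\fg}{\mathfrak g}\newcommand{\ft}{\mathfrak t}
\newcommand{\MD}{M_{\mathrm{Dol}}}\newcommand{\MB}{M_{\mathrm B}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\sslash}{\mathbin{/\mkern-6mu/}}
\DeclareMathOperator{\IC}{IC}\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\Gr}{Gr}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{im}\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title[$P=W$ for wild character varieties]
{The $P=W$ conjecture for wild character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected complex reductive group. At finitely many points of
a compact Riemann surface, prescribe an irregular type and the closure of a
conjugacy class of formal monodromies. We prove that wild nonabelian Hodge
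theory carries the weight filtration on the intersection cohomology of the
resulting character variety to the perverse filtration of the Hitchin map.
The irregular types may be ramified and may have several levels, and no
genericity is assumed. Su's theorem is the tame generic case.

For generic parameters we measure the $L^2$ norm of a cohomology class on
large balls of the hyperk\"ahler metric. One complex structure bounds this
norm from above in terms of the weight, and another bounds it from below in
terms of the perversity. Together with a curious hard Lefschetz theorem
this gives $P=W$. A unitary deformation of the formal monodromy then
reaches all parameters.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{Two moduli spaces attached to an irregular curve}

Fix a connected smooth projective complex curve $C$ of genus $g$ and a
finite, possibly empty, subset $D$. Let $G$ be a connected complex
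reductive group, with maximal torus $T$ and $\ft=\Lie T$.

\emph{The Betti side.} Let $z$ be a coordinate at $p\in D$. An
\emph{irregular type} is an element $Q_p\in z^{-1/e}\ft[z^{-1/e}]$, for some
$e\ge1$, such that
\[
 H_p^\partial=\{m\in G:\ \Ad(m)Q_p(\mathrm e^{2\pi i}z)=Q_p(z)\}
\]
is nonempty. This set is a coset of the Levi subgroup $H_p=Z_G(Q_p)$.
Meromorphic $G$-connections with these irregular types are classified by
Stokes local systems. Such an object has a \emph{formal monodromy}
$m_p\in H_p^\partial$, defined up to $H_p$-conjugacy. Fix an $H_p$-conjugacy
class $\cC_p\subset H_p^\partial$ for each $p$. The \emph{wild character
variety} $\MB$ is the affine moduli space of Stokes local systems with
$m_p\in\overline\cC_p$ \cite{Boa14,BY15}. When all $Q_p$ vanish, it is the
character variety of $C\setminus D$ with local monodromies in
$\overline\cC_p$.

\emph{The Dolbeault side.} The same data determine a moduli space $\MD$ of
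polystable parahoric $G$-Higgs bundles with irregular parts $-\frac12dQ_p$.
It has a projective Hitchin map $h:\MD\to\cA$ to an affine space.

\emph{Nonabelian Hodge theory.} Harmonic metrics give a bijection
$\Psi:\MD\to\MB$, by work of Sabbah, Biquard--Boalch, Mochizuki and
Huang--Sun \cite{Sab99,BB04,Moc21,HS23}. The definitions are recalled in
Section~\ref{sec:background}.

\subsection{The $P=W$ conjecture}

The conjecture of de~Cataldo, Hausel and Migliorini \cite{dCHM12} compares
the perverse filtration of $h$ with the weight filtration of $\MB$. For
singular spaces it is stated in intersection cohomology
\cite{dCMa20,FM22}:
\begin{equation}\label{eq:PW}
 P_k\IH^j(\MD,\Q)=\Psi^*W_{2k}\IH^j(\MB,\Q)=\Psi^*W_{2k+1}\IH^j(\MB,\Q).
\end{equation}
The closest earlier results are these.
\begin{itemize}[leftmargin=2em]
\item For $\GL_n$ on a closed curve in coprime degree there are proofs by
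Maulik--Shen \cite{MS24}, Hausel--Mellit--Minets--Schiffmann \cite{HMMS}
and Maulik--Shen--Yin \cite{MSY25}. The second also covers generic
parabolic Higgs bundles.
\item Su \cite[Theorem~A]{Su26} proved \eqref{eq:PW} for every $G$ when
$D\ne\varnothing$, all $Q_p$ vanish, and the semisimple parts of the
classes $\cC_p$ are generic.
\item Felisetti--Mauri \cite{FM22} treated singular spaces of closed curves
in genus one, and in genus two and rank two. A paper of Fu \cite{Fu} on the
intersection cohomology conjecture for reductive groups is cited in the
recent literature. We have not seen it, and we claim no priority for
$D=\varnothing$.
\item A wild version for $\GL_n$ was proposed by Hausel--Mereb--Wong
\cite{HMW19}. Szab\'o \cite{Sza21} proved it for the Painlev\'e spaces.
\item Curious hard Lefschetz for generic tame $\GL_n$-character varieties
is a theorem of Mellit \cite{Mel25}. It is extended to all $G$ in
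\cite[\S5]{Su26}.
\end{itemize}
Irregular singularities remove the $\C^*$-action on which the families in
\cite{Su26} depend. Nongeneric parameters introduce strictly semistable
points. We use a different method, which handles both.

\subsection{Main results}

For a reducible variety, $\IH^*$ is the direct sum over the irreducible
components. On each component the perverse filtration is centered at half
the dimension (\S\ref{subsec:filtrations}).

\begin{mainthm}[Wild $P=W$]\label{thm:A}
Let $G$, $C$, $D$, the irregular types $Q_p$ and the classes $\cC_p$ be
arbitrary. Then $\Psi$ is a homeomorphism, every irreducible component of
$\MB$ has even dimension, and \eqref{eq:PW} holds for all $j$ and $k$.
\end{mainthm}

The main theorem of \cite{Su26} is the tame generic case. Its central twist
can be absorbed into one class, and its normalization by the defect of $h$
agrees with ours \cite[Theorems~4.6 and~4.9]{Su26}. That theorem is not
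used in our proof.

\begin{maincor}\label{cor:B}
Let $M$ be an irreducible component of $\MB$, of dimension $2N$. Then
$\IH^*(M)$ is Hodge--Tate, and an $h$-ample class $\eta$ induces
isomorphisms
\[
 \eta^i:\Gr^W_{2N-2i}\IH^j(M)\xrightarrow{\ \sim\ }
 \Gr^W_{2N+2i}\IH^{j+2i}(M)\qquad(i\ge0).
\]
If $\MB$ is rationally smooth, then \eqref{eq:PW} holds in ordinary
cohomology.
\end{maincor}

The central step is a criterion in which no moduli problem appears.

\begin{mainthm}[A metric criterion]\label{thm:C}
Let $M$ be a complete connected Ricci-flat orbifold of real dimension $4N$,
K\"ahler for two complex structures $I$ and $J$. Suppose that $M_I$ and
$M_J$ are algebraic quotient orbifolds, that the coarse space of $M_J$ is
affine, and that $h:M_I\to\cA$ is a projective map to an affine space. Let
$r$ be the distance from a base point. Assume:
\begin{enumerate}[label=(\roman*)]
\item $|h|$ is bounded by a polynomial in $r$;
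\item $\log(1+|F|)=O((1+r)^{1+\epsilon})$ for every regular function $F$ on
$M_J$ and every $\epsilon>0$;
\item $M_J$ satisfies curious hard Lefschetz
(Definition~\ref{def:lefschetz}).
\end{enumerate}
Then $P_kH^*(M_I)=W_{2k}H^*(M_J)=W_{2k+1}H^*(M_J)$ for all $k$.
\end{mainthm}

\begin{remark}
The existence theory of wild harmonic metrics and of the hyperk\"ahler
metric is an input; it is stated in \S\ref{subsec:nah}. The continuity of
$\Psi$, which we need in families, is proved here. For unramified types and
fixed parameters compare \cite{HS24}. As in \cite{Su26}, the Betti
filtration weights are zero, so that $\MB$ is affine.
\end{remark}

\subsection{Strategy of the proof}

\emph{Growth of norms.} Let $\|a\|_R$ be the least $L^2$ norm, on the ball
of radius $R$, of a closed form representing $a\in H^j(M)$. This number
depends only on the Riemannian metric. We show that it changes by a bounded
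factor when a suitable potential of size $R^2$ is added to a K\"ahler form
(Proposition~\ref{prop:comparison}). A potential for $J$ then gives
$\|a\|_R^2\le R^{2N+w-2j+o(1)}$ when $a$ has weight at most $w$. A potential
for $I$ gives $\|a\|_R^2\ge R^{2c-o(1)}$ when $a$ is nonzero over a general
affine subspace of codimension $c$ in $\cA$. Hence $W_{2k+1}\subset P_k$.
As in \cite{MS24}, one inclusion suffices when both filtrations are
symmetric.

\emph{The hypotheses.} Curious hard Lefschetz follows from an extension of
Mellit's stratification to Stokes data. Hypothesis (ii) is proved by
integrating recessive solutions along well-chosen rays.

\emph{Specialization.} We multiply the formal monodromies by small unitary
elements. On the Dolbeault side only the parabolic weights move, inside one
chamber, so the Hitchin map is constant along the deformation. On the Betti
side the family extends to an orbifold resolution of the special fiber. The
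intersection cohomology of $\MB$ is extracted from this resolution.

\begin{example}[Rank one]
For $G=\C^*$ the space $M=(\C^*)^{2g}$ is the flat product of $\R^{2g}$ and
a compact torus. A nonzero class in $H^j$ has a parallel representative,
and $\|a\|_R^2\asymp R^{2g}$. Both bounds are attained, with $w=2j$ and
$c=N=g$.
\end{example}

\subsection{Organization}

Section~\ref{sec:background} states the results that we quote.
Sections~\ref{sec:potential} and~\ref{sec:criterion} prove
Theorem~\ref{thm:C}. Sections~\ref{sec:chl} and~\ref{sec:size} supply its
hypotheses. Section~\ref{sec:families} studies the unitary deformation, and
Section~\ref{sec:proof} completes the proof.

\subsection*{Conventions}
Cohomology is rational, and is complexified when we use differential forms.
We fix $G\subset\SL(V)$ and a maximal compact subgroup $K=G\cap U(V)$
compatible with $T$. The trace form is $\kappa$, and $\re$ denotes the
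Hermitian part. Moduli stacks are rigidified by $Z(G)$. In estimates, $C$
denotes a constant that may change from line to line.

\section{Background}\label{sec:background}

\subsection{The two filtrations}\label{subsec:filtrations}

Let $X$ be irreducible of dimension $2N$, and let $h:X\to\cA$ be
projective. Put
\[
 P_k\IH^j(X)=\im\bigl[\mathbb H^{j-N}(\cA,{}^p\tau_{\le k}(Rh_*\IC_X[-N]))
 \to\IH^j(X)\bigr].
\]
The decomposition theorem and relative hard Lefschetz give
\begin{equation}\label{eq:Psym}
 \dim P_k+\dim P_{2N-k-1}=\dim\IH^*(X).
\end{equation}
For an orbifold $X$, the theorem of de~Cataldo--Migliorini
\cite[Theorem~4.1.1]{dCM10} reads
\begin{equation}\label{eq:flag}
 P_kH^j(X)=\ker\bigl[H^j(X)\to H^j(h^{-1}\Lambda)\bigr],
\end{equation}
where $\Lambda\subset\cA$ is a general affine subspace of codimension
$\max(0,N+k+1-j)$. Weights on intersection cohomology are those of
\cite{Sai90}.

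\begin{definition}\label{def:lefschetz}
Let $\Omega\in H^2(X,\C)$ and let $n$ be even. The pair $(X,\Omega)$ is
\emph{Lefschetz of middle weight $n$} if $H_c^*(X)$ is Hodge--Tate and
$\Omega^i:\Gr^W_{n-2i}H_c^j\to\Gr^W_{n+2i}H_c^{j+2i}$ is bijective for all
$i\ge0$ and $j$. An orbifold $X$ satisfies \emph{curious hard Lefschetz} if
this holds for some $\Omega$ with $n=\dim X$.
\end{definition}

In the last case Poincar\'e duality gives the same isomorphisms for $H^*$.
By strictness and the five lemma, the Lefschetz property passes from a
closed subset and its complement to their union. It holds on the base of an
affine-space bundle of rank $b$ if and only if it holds on the total space,
with the middle weight increased by $2b$. It holds for a torus of dimension
$n$ with an invariant symplectic form.

\subsection{Stokes local systems}\label{subsec:stokes}

If $D$ is empty we add a point with $Q=0$ and $\cC=\{1\}$, which changes
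neither moduli space. We often omit the index $p$. Near $p$ write
$z=\exp(-\tau+i\theta)$ with $\theta\in\R$.

Let $V_\theta$ be generated by the root groups $U_\alpha$ such that
$\re\alpha(Q)\to-\infty$ on a sector around $\theta$. Away from the discrete
set of \emph{Stokes directions}, $P_\theta=HV_\theta$ is parabolic. A
\emph{framed Stokes structure} on a $G$-local system consists of cosets
$g_\theta V_\theta$ of flat frames, with $g_\theta$ locally constant for a
suitable local choice. We require $g_{\theta+2\pi}\in g_\theta V_\theta m$,
as frames on the same sector, for a fixed $m\in H^\partial$. The group $H$
changes the framing by right multiplication. An unframed structure is
equivalent to the family of flags $g_\theta P_\theta$.

Fix $o\in C\setminus D$. Local systems with a frame at $o$ and a framed
Stokes structure at each $p$ form a smooth affine variety $\bR$, with an
action of $\bG=G\times\prod H_p$. The formal monodromies are moment maps
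\cite{Boa14,BY15}. In particular, the cokernel of the differential of
$(m_p)_p$ at a point is dual to the Lie algebra of its stabilizer. We have
$\MB=\{m_p\in\overline\cC_p\}\sslash\bG$. A point is \emph{stable} if its
orbit is closed and its stabilizer is finite modulo $Z(G)$.

Let $n$ be the semisimple part of an element of $\cC$. By \cite{Ste68} we
may assume that $n$ normalizes $T$ and a Borel subgroup $B_H=TU_H$ of $H$.
After conjugation by $T$ we have $n=n_c\exp(2\pi b)$, where $n_c\in K$ and
$b\in\ft$ is Hermitian and fixed by $n_c$. Put $L=Z_H(n)$ and
$U_L=U_H\cap L$.

A \emph{test tuple} is a family $(\lambda_p)_{p\in D}$ of Weyl conjugates of
one fundamental coweight of $G_\der$, with $\Ad(n_p)\lambda_p=\lambda_p$.
There are finitely many test tuples. Let $\delta_\lambda$ be the determinant
of $Z_G(\lambda)$ on the positive weight part of $\fg$.

\begin{definition}
The data are \emph{regular generic} if $\cC_p$ is the class of $n_p$ and
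$L_p=T^{n_p}$ for all $p$, and $\prod_p\delta_{\lambda_p}(n_p)\ne1$ for
every test tuple.
\end{definition}

\begin{lemma}\label{lem:stable}
For regular generic data all points are stable, and $\MB$ is the coarse
space of an orbifold.
\end{lemma}

\begin{proof}
Otherwise some point with closed orbit is fixed by a noncentral
cocharacter. The Stokes local system then reduces to a proper Levi
subgroup. The center of that subgroup contains a conjugate $\lambda$ of a
multiple of a fundamental coweight, which gives a test tuple. The character
$\delta_\lambda$ kills commutators and unipotent elements. Applying it to
the surface relation contradicts genericity. Smoothness follows from the
moment map property.
\end{proof}

\subsection{The wild nonabelian Hodge correspondence}\label{subsec:nah}

A metric on a flat $G$-bundle splits the connection into a unitary part and
a Hermitian part $\Theta=\Phi+\Phi^\dagger$. Near $p$ put
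\[
 f=\re Q+b\theta,\qquad \varphi=2\Phi(z\partial_z),\qquad
 \varphi_0=-zQ'(z)+ib .
\]
Thus $\re\varphi_0=\partial_\tau f$. A harmonic bundle has \emph{type
$(Q,b)$} if, at each $p$ and in each representation, the eigenvalues of
$\varphi$ differ from those of $\varphi_0$ by $o(1)$.

The compact parts $n_c$ are the parabolic weights. We describe $\MD$ by
nearby rational weights in the same facet and on the same stability walls;
compare \cite[Lemma~4.1]{Su26}. On a suitable Galois cover $\widetilde C$ of
$C$, its points are the polystable equivariant $G$-Higgs bundles of degree
zero with isotropy given by these weights, and with
\[
 \Phi=\tfrac12(\varphi_0+\mathsf N)\,dz/z+\text{holomorphic terms}
\]
in an equivariant frame. Here $\mathsf N$ lies in the closure of the
nilpotent $L$-orbit determined by $\cC$.

\begin{theorem}[Wild nonabelian Hodge theory]\label{thm:nah}\leavevmode
\begin{enumerate}[label=(\roman*)]
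\item The space $\MD$ is a variety and $h$ is projective. They depend on
the weights only through their facet and their position relative to a
locally finite set of walls.
\item Each closed orbit in $\{m_p\in\overline\cC_p\}$ comes from a harmonic
bundle of type $(Q,b)$, unique up to isomorphism. Every harmonic bundle of
type $(Q,b)$ gives a closed orbit in $\bR$. Prolongation of the Higgs bundle
defines a bijection $\Psi^{-1}:\MB\to\MD$.
\item For regular generic data, the orbifold of harmonic bundles is the
hyperk\"ahler quotient of an affine space of connections with its $L^2$
metric. On this affine space $\Theta+df$ is square integrable near $D$. Two
of the complex structures of the quotient are those of $\MD$ and $\MB$.
\end{enumerate}
\end{theorem}

For $\GL_n$, part (ii) is \cite{Sab99,BB04} and, in full generality,
\cite{Moc11,Moc21}. Part (iii) is due to Biquard--Boalch \cite{BB04}. For
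general $G$ and unramified types see \cite{HS23,HS24}. The statement above
is the equivariant form of these results on $\widetilde C$, where the types
are unramified. Indeed, (ii) passes to equivariant $G$-bundles by
compatibility with tensor products and morphisms, as in the proof of
\cite[Theorem~4.9]{Su26}. For (iii), the invariant $\fg$-valued connections
form a closed quaternionic affine subspace of the space used in \cite{BB04}.
Their deformation complex is an orthogonal direct summand of the one studied
there. So the Fredholm theory and the slices restrict, and the obstruction
space of the summand is central by Lemma~\ref{lem:stable}. For (i), $\MD$ is
closed in the moduli space of equivariant meromorphic Higgs bundles. That
space is finite over the nonequivariant one \cite[Lemma~B.4 and
Proposition~4.2]{Su26}, which is projective over its Hitchin base
\cite{FHZ26}.

If $\chi$ is a character of $H$ that is dominant for $P_\theta$, let
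$v_\chi$ be a unit highest weight vector in the corresponding representation
of $G$. The flat section $g_\theta v_\chi$ is the \emph{recessive solution}.

\begin{theorem}[{Asymptotics, \cite[Chapters~7 and~8]{Moc11}}]
\label{thm:asymptotics}
Consider a harmonic bundle of type $(Q,b)$, and use the metric
$d\tau^2+d\theta^2$.
\begin{enumerate}[label=(\roman*)]
\item The eigenvalues of $\varphi$ approach those of $\varphi_0$
exponentially, and the unitary curvature is $O(\tau^{-2})$. The irregular
eigenvalues define a reduction to $H$ on the universal cover of the
punctured disk. It is unitary and parallel up to
$O(\exp(-\epsilon\mathrm e^{\tau/e}))$. The constants depend only on $Q$,
$b$ and a bound for $|h|$.
\item The frame $g_\theta\exp(-f)$ is at distance $O(\log\tau)$ from a
unitary frame.
\end{enumerate}
\end{theorem}

Asymptotic integration gives two consequences of (i). Let $\mathcal L_\chi$
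be the line bundle associated with the $H$-reduction and a character $\chi$.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A:line} Along a non-Stokes ray, $\C g_\theta v_\chi$ is the only
flat line asymptotic to $\mathcal L_\chi$. The convergence is uniform when
$|h|$ is bounded.
\item\label{A:norm} The framing can be chosen so that
$|g_\theta v_\chi|\exp(-\chi(f))\to1$ for all non-Stokes $\theta$ and all
$\chi$ dominant for $P_\theta$.
\end{enumerate}
For \ref{A:norm}, note that a framing gives an asymptotically flat section
of each $\mathcal L_\chi$ on the whole cover. The Hermitian part of the
induced connection is $-d\chi(f)$ up to an exponentially small term. So the
limit is independent of $\theta$ and multiplicative in $\chi$, and it can be
normalized by an element of $H$.

\begin{lemma}[{\cite[Lemma~A.5 and the proof of Proposition~A.6]{Su26}}]
\label{lem:prolong}
Let Hermitian holomorphic $G$-bundles converge smoothly on compact subsets
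of $C\setminus D$, with curvature uniformly $O(\tau^{-2})$. Suppose that
their growth weights are constant, or converge within one facet on which the
fractional parts of the weights in the defining tensor representations keep
their order. Then, along a subsequence, their prolongations to
$\widetilde C$ have holomorphic frames converging to frames of the
prolongation of the limit.
\end{lemma}

The weights are constant in \cite{Su26}. The proof there uses this only to
keep them at a positive distance from finitely many excluded values, which
also holds for convergent weights.

\section{Changing the K\"ahler potential}\label{sec:potential}

Let $(M,\omega)$ be a complete K\"ahler orbifold, and let $B(R)$ be the ball
of radius $R$ about a base point. For $a\in H^j(M)$ and another K\"ahler
form $\omega'$ put
\[
 \|a\|_{R,\omega'}=\inf\bigl\{\|\alpha\|_{L^2(B(R),\omega')}:\
 \alpha\text{ is a smooth closed form on $M$ of class }a\bigr\}.
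\]
Balls always refer to $\omega$. In this section $C$ depends only on the
dimension. The use of a bounded primitive goes back to Donnelly--Fefferman
and Gromov \cite{DF83,Gro91}.

\begin{lemma}[First variation]\label{lem:variation}
Let $\omega_\sigma$ be a smooth family of K\"ahler forms with
$\partial_\sigma\omega_\sigma=d\vartheta$. For a smooth compactly supported
form $\gamma$,
\[
 \bigl|\partial_\sigma\|\gamma\|^2\bigr|\le
 C\sup_{\operatorname{supp}\gamma}|\vartheta|\cdot\|\gamma\|\,
 \bigl(\|d\gamma\|+\|d^*\gamma\|\bigr),
\]
where all norms refer to $\omega_\sigma$.
\end{lemma}

\begin{proof}
Let $\mathsf L$ be multiplication by $\omega_\sigma$. At a point, let
$\mu_i$ be the eigenvalues of $d\vartheta$ in a unitary coframe. The
logarithmic derivative of $|dz_I\wedge d\bar z_J|^2\,d\mathrm{vol}$ is
$\sum_i\mu_i-\sum_I\mu_i-\sum_J\mu_i$. This is the eigenvalue of
$[\mathsf L^*,d\vartheta\wedge\cdot\,]$ on the same form. Therefore
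\[
 \partial_\sigma\|\gamma\|^2=
 \langle d\vartheta\wedge\gamma,\mathsf L\gamma\rangle
 -\langle d\vartheta\wedge\mathsf L^*\gamma,\gamma\rangle .
\]
Apply to both terms the identity
\[
 \langle d\vartheta\wedge\gamma_1,\gamma_2\rangle=
 \langle\vartheta\wedge\gamma_1,d^*\gamma_2\rangle+
 \langle\vartheta\wedge d\gamma_1,\gamma_2\rangle .
\]
The Laplacian commutes with $\mathsf L$ and $\mathsf L^*$. Decomposing
$\gamma$ into Lefschetz components therefore shows that the Dirichlet
energies of $\mathsf L\gamma$ and $\mathsf L^*\gamma$ are at most
$C(\|d\gamma\|^2+\|d^*\gamma\|^2)$.
\end{proof}

\begin{proposition}[Comparison of norms]\label{prop:comparison}
Let $\psi=\sum u_i^2$, where the $u_i\ge0$ are finitely many smooth
plurisubharmonic functions. Suppose $\psi\le R^2$ on $B(2R)$, and put
$\omega_1=\omega+dd^c\psi$. Then
\[
 \|a\|_{R,\omega}\le C\|a\|_{2R,\omega_1},\qquad
 \|a\|_{R,\omega_1}\le C\|a\|_{2R,\omega}.
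\]
\end{proposition}

\begin{proof}
\emph{Idea.} The two metrics need not be uniformly comparable. We join them
by dyadic steps, and show that the losses in the norm and in the radius are
summable.

Put $\omega_s=\omega+s\,dd^c\psi$. By Cauchy--Schwarz,
$d\psi\wedge d^c\psi\le2\psi\,dd^c\psi$. Hence
$|d^c\psi|_{\omega_s}\le CRs^{-1/2}$ on $B(2R)$.

\emph{One step.} Fix $s_0\le\frac12$ and put $\delta=s_0^{1/4}$. Traverse
$[s_0,2s_0]$ in either direction with an affine parameter $\sigma\in[0,1]$,
from $\omega'$ to $\omega''$. The derivative of the K\"ahler form is
$d\vartheta$, with $\vartheta=\pm s_0d^c\psi$. Throughout the step,
\[
 |\vartheta|\le C\delta^2R,\qquad |d\vartheta|\le C .
\]
Let $R'=R''+\delta R/6\le2R$. Choose a smooth $\chi$ with $0\le\chi\le1$,
equal to $1$ on $B(R'')$, compactly supported in $B(R')$, and with
$|d\chi|_\omega\le C/(\delta R)$. This bound also holds for every
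$\omega_s\ge\omega$. Define
\[
 w_\sigma=\chi^2+\delta\mathrm e^{-C_0\sigma},\qquad
 E(\sigma)=\inf_\alpha\int_{B(R')}w_\sigma|\alpha|_\sigma^2\,
 d\mathrm{vol}_\sigma ,
\]
where $\alpha$ runs over the representatives of $a$. Since
$|d\vartheta|\le C$, we can choose $C_0$, depending only on the dimension,
so that $\mathrm e^{-C_0\sigma}|\alpha|_\sigma^2\,d\mathrm{vol}_\sigma$ is
pointwise nonincreasing for every $\alpha$.

Fix $\sigma$. The infimum is attained by some $\alpha$ in the $L^2$ closure
of the representatives. It satisfies $d\alpha=0$ and
$d^*(w_\sigma\alpha)=0$, so it is smooth in $B(R')$. We have
$\chi|dw_\sigma|/w_\sigma\le2|d\chi|$, and hence
\[
 |d(\chi\alpha)|+|d^*(\chi\alpha)|\le4|d\chi|\,|\alpha| .
\]
Moreover $\|\chi\alpha\|^2\le E$ and $\|\alpha\|^2\le CE/\delta$. Use
$\alpha$ as a competitor at nearby parameters. By
Lemma~\ref{lem:variation}, the upper right derivative of the continuous
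function $E$ is at most
\[
 \partial_\sigma\|\chi\alpha\|^2\le
 C\,\delta^2R\cdot(\delta R)^{-1}\cdot\delta^{-1/2}E=C\delta^{1/2}E .
\]
It follows that
\begin{equation}\label{eq:step}
 \|a\|^2_{R'',\omega''}\le E(1)\le\mathrm e^{C\sqrt\delta}E(0)
 \le(1+\delta)\,\mathrm e^{C\sqrt\delta}\,\|a\|^2_{R',\omega'} .
\end{equation}

\emph{Iteration.} Apply \eqref{eq:step} with $s_0=2^{-i}$ for
$1\le i\le l$. The radius changes in total by less than $R$, since
$\sum_i2^{-i/4}<6$. The product of the factors is bounded independently of
$l$. This proves both inequalities with $\omega_{2^{-l}}$ in place of
$\omega$. These forms converge to $\omega$ uniformly on the compact closure
of $B(2R)$.
\end{proof}

\section{Growth of norms determines the filtrations}\label{sec:criterion}

Assume the hypotheses of Theorem~\ref{thm:C}, and put $d=2N$. The norm
$\|a\|_R$ is the same for the two K\"ahler forms $\omega_I$ and $\omega_J$.
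We write $A\lessapprox B$ if $A=O(R^\epsilon B)$ as $R\to\infty$, for every
$\epsilon>0$.

Choose a smooth projective orbifold compactification $\overline M$ of $M_J$
whose boundary $\sum D_i$ has simple normal crossings; see \cite{Kre09}. Let
$x_i=-\log|s_i|^2\ge0$, where $s_i$ defines $D_i$ and the norm is smooth. Let
$\ell=\log(2+\sum|F_k|^2)$, where the $F_k$ generate the ring of regular
functions. Then $x_i\le C\ell$, and $\ell\lessapprox R$ on $B(4R)$ by
hypothesis~(ii).

\begin{lemma}\label{lem:volume}
$\Vol B(R)\lessapprox R^d$.
\end{lemma}

\begin{proof}
Curious hard Lefschetz, applied to $1\in H^0$, gives $\Gr^W_{2d}H^d\ne0$.
Thus $F^dH^d\ne0$, and there is a nonzero holomorphic $d$-form $\sigma$ with
logarithmic poles. The function $|\sigma|^2$ is subharmonic because the
metric is Ricci-flat. Fix $y$ with $\sigma(y)\ne0$. For large $R$ the mean
value inequality of Li--Schoen \cite{LS84} gives
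\[
 |\sigma(y)|^2\Vol B(R)\le C\int_{B(2R)}|\sigma\wedge\bar\sigma| .
\]
This inequality holds on orbifolds, since it follows from volume doubling
and the Poincar\'e inequality, for which see \cite{GKMS18}. The integral is
$\lessapprox R^d$, because the poles are logarithmic and
$x_i\lessapprox R$.
\end{proof}

\begin{proposition}[The weight bound]\label{prop:upper}
If $a\in W_wH^j(M_J)$, then $\|a\|_R^2\lessapprox R^{d+w-2j}$.
\end{proposition}

\begin{proof}
We may assume $j\le w\le2j$. By Deligne's description of the weight
filtration \cite{Del71}, $a$ has a representative $\alpha$ which is locally a
sum of products of at most $w-j$ boundary factors $dz_i/z_i$ with a smooth
form on $\overline M$.

Let $\eta$ be an orbifold K\"ahler form on $\overline M$ which is the
curvature of a line bundle $\mathcal L$ from the coarse space. On the affine
space $M_J$ choose regular sections $e_k$ generating $\mathcal L^{-1}$. The
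function $\log\sum|e_k|^2$ is $O(\ell)$, and its $dd^c$ is at least $\eta$.
Adding a multiple of $\ell$ gives a function $u_0$ with $0\le u_0\le C\ell$
and $dd^cu_0\ge\eta$. The functions $u_i=x_i+Cu_0$ are plurisubharmonic for
large $C$. Put
\[
 \psi=R^{-\epsilon}\Bigl((u_0+R)^2+\sum_{i\ge1}u_i^2\Bigr).
\]
For large $R$ we have $\psi\le R^2$ on $B(4R)$, and
\[
 \omega_1=\omega_J+dd^c\psi\ \ge\ C^{-1}R^{-\epsilon}
 \Bigl(R\,\eta+\sum_idx_i\wedge d^cx_i\Bigr).
\]
For $\omega_1$, a fixed smooth one-form on $\overline M$ therefore has squared
length $O(R^{\epsilon-1})$. The form $dz_i/z_i$ differs from $-\partial x_i$
by a smooth form, so it has squared length $O(R^\epsilon)$. Hence
$|\alpha|^2_{\omega_1}\le CR^{j\epsilon+w-2j}$ at every point.

Apply Proposition~\ref{prop:comparison} first to $a$ and then to
$1\in H^0$. We obtain
\[
 \|a\|_R^2\le CR^{j\epsilon+w-2j}\Vol_{\omega_1}B(2R)
 \le CR^{j\epsilon+w-2j}\Vol B(4R).
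\]
Now use Lemma~\ref{lem:volume}.
\end{proof}

\begin{proposition}[The perverse bound]\label{prop:lower}
If $a$ is nonzero on $h^{-1}\Lambda$ for a general affine subspace $\Lambda$
of codimension $c\ge0$, then $R^{2c}\lessapprox\|a\|_R^2$.
\end{proposition}

\begin{proof}
Write $h^{-1}\Lambda=q^{-1}(0)$, where $q:M_I\to\C^c$ is an affine function
of $h$ and $0$ is a regular value. By Poincar\'e duality there is a closed
compactly supported form $\beta$ on $q^{-1}(0)$ with $\int a\wedge\beta=1$.
Trivialize $q$ near the support of $\beta$. Put $\gamma=\beta\wedge q^*\mu$,
where $\mu$ is a $2c$-form of integral one supported near $0$. Then $\gamma$
is closed and compactly supported, and $\int_Ma\wedge\gamma=1$.

Take $\psi=S\log^2(2+|q|^2)$ with $S=R^{2-\epsilon}$. By hypothesis~(i),
$\psi\le R^2$ on $B(2R)$ for large $R$. On the support of $\gamma$, the form
$\omega_1=\omega_I+dd^c\psi$ is uniformly comparable to
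$\omega_I+Sq^*\omega_{\C^c}$. There its volume form is $O(S^c)$, while
$|\gamma|^2_{\omega_1}=O(S^{-2c})$. So
$\|\gamma\|^2_{\omega_1}=O(S^{-c})$. Cauchy--Schwarz and
Proposition~\ref{prop:comparison} give
$S^c\le C\|a\|^2_{R,\omega_1}\le C\|a\|_{2R}^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Suppose $a\in W_{2k+1}H^j$ and $a\notin P_k$. By \eqref{eq:flag} and the two
propositions,
\[
 2(N+k+1-j)\le2N+2k+1-2j,
\]
which is false. Hence $W_{2k+1}\subset P_k$ for all $k$, and in particular
$W_{2(d-k-1)}\subset P_{d-k-1}$. Curious hard Lefschetz gives
$\dim W_{2k+1}+\dim W_{2(d-k-1)}=\dim H^*(M)$. By \eqref{eq:Psym}, both
inclusions are equalities.
\end{proof}

\section{Curious hard Lefschetz for Stokes data}\label{sec:chl}

\begin{theorem}\label{thm:chl}
For regular generic data, $\MB$ satisfies curious hard Lefschetz.
\end{theorem}

The method is that of Mellit \cite{Mel25} and Su \cite[\S5]{Su26}, and it
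rests on Deodhar's decomposition \cite{Deo85}. We keep redundant unipotent
variables, so that handles and Stokes factors can be treated together.

\subsection{A presentation and a two-form}

At each $p$ choose non-Stokes directions
$\theta_0<\dots<\theta_{k_p}=\theta_0+2\pi$, with at most one Stokes
direction between neighbors. The groups $U_{p,i}=U_HV_{\theta_i}$ are
maximal unipotent subgroups normalized by $T$. Conjugating the data by
$N_G(T)$, we assume that $U_{p,0}=U$ for all $p$. Put
\[
 \nu=\dim U,\qquad
 \ell_p=\sum_{i<k_p}\dim U_{p,i}/(U_{p,i}\cap U_{p,i+1}),\qquad
 t_p=\dim T^{n_p},\qquad z_G=\dim Z(G).
\]
Single out $p_1\in D$. Let $Z$ be the variety of solutions of
\begin{equation}\label{eq:relation}
 y_{p_1}\prod_{j=1}^g[a_j,b_j]\prod_{p\ne p_1}c_py_pc_p^{-1}=1,\qquad
 y_p=u_{p,0}\cdots u_{p,k_p}n_p^{-1},
\end{equation}
with $u_{p,i}\in U_{p,i}$ and $a_j,b_j,c_p\in G$. We call the last
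$E=2g+|D|-1$ variables the \emph{edge variables}. The group
$\TT=\prod_pT^{n_p}/Z(G)$ acts by changing frames.

The $u_{p,i}$ are the transitions between successive frames. Allowing $U_H$
in these transitions changes nothing, because $U_H$ acts simply transitively
on $n_pU_H$ by conjugation. Forgetting the frames thus makes $[Z/\TT]$ an
affine-space bundle over the orbifold $\MB$. Its rank $\beta_0$ and the
dimension $d$ of $\MB$ are
\begin{equation}\label{eq:dims}
 \beta_0=\sum_p\bigl((k_p+1)\nu-\ell_p\bigr),\qquad
 d=(E-1)\dim G+\sum_p(\ell_p-t_p)+2z_G .
\end{equation}

For maps $x,y$ from a smooth variety to $G$, put
$\mathsf B(x,y)=\kappa(x^{-1}dx\wedge dy\,y^{-1})$. This is a group cocycle.
It defines a central extension of the group of maps by two-forms, with
product
\[
 (x,\alpha)(y,\beta)=(xy,\ \alpha+\beta+\mathsf B(x,y)).
\]
Write $\hat x=(x,0)$. We have $\mathsf B(x,y)=0$ in the following cases: one
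map is constant; $y=x^{-1}$; both maps factor through one function; one map
takes values in a Borel subgroup and the other in its unipotent radical.
Consequently:
\begin{equation}\label{eq:rules}
 \parbox{0.85\textwidth}{The lift $x\mapsto\hat x$ is multiplicative on each
 maximal unipotent subgroup normalized by $T$. On these subgroups it
 commutes with conjugation by maps to $N_G(T)$.}
\end{equation}

Put a hat on each variable and each $n_p$ in \eqref{eq:relation}. The product
is $(1,\Omega)$ for a two-form $\Omega$ on $Z$. It does not depend on the
choice of lifts of the edge variables, since each occurs together with its
inverse.

The form $\Omega$ is closed. Indeed, $d\mathsf B$ is the coboundary of a
multiple of the Cartan three-form, which vanishes on unipotent groups and
changes sign under inversion. By \eqref{eq:rules}, $\Omega$ is unchanged when
we act by an arbitrary map to $\prod T^{n_p}$. So it descends to $[Z/\TT]$
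and defines a class in $H^2(\MB,\C)$.

\subsection{The strata}

\begin{proof}[Proof of Theorem~\ref{thm:chl}]
\emph{Idea.} Up to affine-space bundles, $\MB$ is a union of tori which
parametrize $N_G(T)$-local systems. On each of them $\Omega$ is an
intersection form.

\emph{1. Bruhat cells.} Stratify $Z$ by the Bruhat types $w_x$ of the edge
variables. On a stratum write each edge variable as $x=u_xn_xu_x'$, with
$n_x\in N_G(T)$ over $w_x$ and with $u_x,u_x'\in U$ unrestricted. This is a
further affine-space bundle. The total rank is now
$\beta=\beta_0+\sum_x(\nu-\ell(w_x))$.

Write $U_{p,i}=\dot w_iU\dot w_i^{-1}$ with constants $\dot w_i\in N_G(T)$,
where $\dot w_0=1$ and $\dot w_{k_p}=n_p^{-1}$. Merging adjacent elements of
$U$ turns \eqref{eq:relation} into
\[
 v_0\,\mathsf m_1v_1\cdots\mathsf m_l\,v_l=1,\qquad l=2E+\sum_pk_p .
\]
Here $v_j\in U$, and each $\mathsf m_j$ is a constant or some $n_x^{\pm1}$.
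The $v_j$, together with the $|D|-1$ variables $u'_{c_p}$, are free
coordinates for all the unipotent variables. To see this, start from $v_l$
and solve leftwards. In a commutator $[a,b]$ one finds $u_b$, $u_a'$, $u_b'$,
$u_a$, in this order.

Write $\mathsf m_j=\dot s_1\cdots\dot s_i\,t$, with a reduced word of fixed
lifts of simple reflections and $t\in T$. For $v\in U$ there is a unique
factorization
\[
 v\,\mathsf m_j=x_{\alpha_1}(\xi_1)\dot s_1\cdots
 x_{\alpha_i}(\xi_i)\dot s_i\,t\,v',\qquad
 v'\in U\cap\mathsf m_j^{-1}U\mathsf m_j .
\]
Apply this from left to right, absorbing each $v'$ into the next $v_j$. We
obtain a word $\mathsf w$ in torus elements and in
$\lambda=2\sum\ell(w_x)+\sum\ell_p$ letters $x_\alpha(\xi)\dot s$. The
relation says that $\mathsf w\in U$, and it then determines $v_l$. The
remaining $(|D|-1+l)\nu-\lambda$ affine coordinates are free.

\emph{2. Walks.} Suppose that an initial segment of $\mathsf w$ lies in $UnU$,
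with $n\in N_G(T)$ over $w$, and append a letter $x_\alpha(\xi)\dot s$. After
translating $\xi$ by a function of the earlier variables, the product lies in
$Un\,x_\alpha(\xi)\dot s\,U$. If $ws>w$, this is $Un\dot sU$ for every $\xi$
(an \emph{up} step). If $ws<w$ and $\xi=0$, it is again $Un\dot sU$ (a
\emph{down} step). If $ws<w$ and $\xi\ne0$ (a \emph{stay}), use
\begin{equation}\label{eq:sl2}
 x_\alpha(\xi)=x_{-\alpha}(\xi^{-1})\,c(\xi)\,x_{-\alpha}(\xi^{-1}),\qquad
 c(\xi)=\begin{pmatrix}0&\xi\\-\xi^{-1}&0\end{pmatrix}_{\!\alpha}.
\end{equation}
The product then lies in $U\gamma n\dot sU$, where $\gamma=nc(\xi)n^{-1}$. As
$\xi$ runs through $\C^*$, the element $\gamma$ runs bijectively through one
$T$-conjugacy class of lifts of a reflection.

Each alternative splits a piece into a closed and an open $\TT$-invariant
part. Consider a resulting piece with $q$ stays. Its walk returns to the
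identity, so there are $(\lambda-q)/2$ up steps. The piece is an iterated
affine-space bundle, of rank
\[
 \beta'=(|D|-1+l)\nu-(\lambda+q)/2,
\]
over the variety $Z'$ defined by
\begin{equation}\label{eq:Nrelation}
 \gamma_q\cdots\gamma_1\,n_{p_1}^{-1}\prod_j[n_{a_j},n_{b_j}]
 \prod_{p\ne p_1}n_{c_p}n_p^{-1}n_{c_p}^{-1}=1 .
\end{equation}
Thus $Z'/\TT$ parametrizes $N_G(T)$-local systems on $C$ minus $|D|+q$
points, with fixed Weyl monodromy and fixed boundary classes.

\emph{3. The tori.} The variety $Z'$ is a fiber of a homomorphism of tori, and
$\TT$ acts by translations. Suppose that $Z'$ is nonempty and that the Weyl
monodromy fixes a noncentral vector of $\ft$. Then \eqref{eq:Nrelation} holds
in a proper Levi subgroup, whose derived group contains the $\gamma_i$. This
contradicts genericity, as in Lemma~\ref{lem:stable}. So the invariants and
coinvariants of $\ft$ are central. Hence $\TT$ has finite stabilizers and the
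equation has rank $\dim T-z_G$. The components of $Z'/\TT$ are tori of
dimension
\[
 a=(E-1)\dim T+q-\sum_pt_p+2z_G .
\]
Substitution in \eqref{eq:dims}, with $\dim G=\dim T+2\nu$, gives
\begin{equation}\label{eq:middle}
 a+2\beta'=d+2\beta .
\end{equation}

\emph{4. The form.} Every identity used in steps 1 and 2 lifts to the central
extension. For \eqref{eq:sl2} this holds because it involves one function,
and for the others it follows from \eqref{eq:rules}. So $\Omega$ is pulled
back from $Z'$, where it is computed by lifting \eqref{eq:Nrelation}. The lift
of $\gamma$ that occurs is $\hat k\,\widehat{c(1)}\,\hat k^{-1}$, where locally
$k=n\,\alpha^\vee(\sqrt\xi)$.

Up to a nonzero constant, this is the standard formula for the two-form on a
moduli space of local systems with fixed boundary classes. At each point it
is the cup-product pairing on the parabolic cohomology $H^1_{\rm par}$ with
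coefficients in $\ft$, which is nondegenerate by Poincar\'e duality
\cite{GHJW97}; compare \cite[Proposition~5.6]{Su26}. Its coefficients in
logarithmic coordinates are constant.

Therefore $Z'/\TT$ is Lefschetz of middle weight $a$. By \eqref{eq:middle} and
the remarks after Definition~\ref{def:lefschetz}, $\MB$ is Lefschetz of
middle weight $d$.
\end{proof}

\section{The size of the Stokes data}\label{sec:size}

Let $C_0\ni o$ be the complement of the disks $\{\tau>0\}$. For a harmonic
bundle of type $(Q,b)$, let $\delta(\tau,\theta)$ be the distance from
$\varphi$ to $\Ad(K)\varphi_0$, and put
\[
 \rho=2+\Bigl(\int_{C_0}|\Phi|^2+\sum_p\int_{\tau>0}\delta^2\,
 d\tau\,d\theta\Bigr)^{1/2}.
\]
Fix a closed embedding of $\bR$ in a vector space.

\begin{proposition}\label{prop:size}
We have $|\Phi|\le C\rho$ on compact sets and $|h|\le C\rho^C$. The Stokes
local system is represented by a point $x\in\bR$, whose frame at $o$ is
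unitary, with
\[
 \log(2+|x|)\le C\rho\sqrt{\log\rho}.
\]
The constants are uniform over harmonic bundles of type $(Q,b)$.
\end{proposition}

\begin{proof}
Call a quantity \emph{controlled} if its norm is at most
$\exp(C\rho\sqrt{\log\rho})$. We express flat frames in a unitary frame at
$o$.

\emph{1. Compact sets.} In a local coordinate, the squared norm of the
coefficient of $\Phi$ is subharmonic. The mean value inequality gives
$|\Phi|\le C\rho$ on compact sets. This bounds $h$, since a point of $\cA$ is
determined by its restriction to a disk. It also shows that parallel
transport along any fixed path is controlled.

\emph{2. One eigenvalue.} Let $J$ be a closed interval without Stokes
directions, and let $\chi$ be dominant on $J$. We work in the corresponding
representation. The weight $\chi$ is simple. For every other weight $\mu$ and
for large $\tau$,
\begin{equation}\label{eq:gap}
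 (\mu-\chi)(\re\varphi_0)\ge C^{-1}\mathrm e^{\tau/e}\qquad(\theta\in J).
\end{equation}
Let $\zeta=z^{1/e}$, and let $c\zeta^{-m}$ be the leading term of
$\prod_{\mu\ne\chi}(\chi-\mu)(\varphi_0)$. The polynomial
$\zeta^m\det(X+\chi(\varphi_0)-\varphi)$ has coefficients holomorphic in
$\zeta$, and it equals $cX$ at $\zeta=0$. Its coefficients are $O(\rho^C)$ on
$|\zeta|=1$. By the Schwarz lemma and Rouch\'e's theorem, $\varphi$ has an
eigenvalue
\begin{equation}\label{eq:eigenvalue}
 \chi(\varphi_0)+O(\rho^C\mathrm e^{-\tau/e})\qquad
 \text{for }\tau\ge\tau_0=C_1\log\rho,
\end{equation}
if $C_1$ is large.

\emph{3. Recessive solutions.} Let $\lambda_{\min}$ be the least eigenvalue of
$\re\varphi$. For $\theta\in J$ we claim that
\begin{equation}\label{eq:least}
 \chi(\partial_\tau f)-\lambda_{\min}\le
 \begin{cases}C(1+\delta)&\text{for all }\tau\ge0,\\
 C(\rho^C+\delta^2)\,\mathrm e^{-\tau/e}&\text{for }\tau\ge\tau_0.\end{cases}
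\end{equation}
Choose a unitary frame at the given point with $|\varphi-\varphi_0|=\delta$.
The first bound is immediate. So is the second if $\delta$ exceeds a small
multiple of the gap \eqref{eq:gap}. Otherwise apply perturbation theory to
the normal operator $\varphi_0$. Both $\lambda_{\min}$ and the real part of
the eigenvalue \eqref{eq:eigenvalue} are equal to
$\re\langle\varphi v_\chi,v_\chi\rangle+O(\delta^2\mathrm e^{-\tau/e})$. This
proves the claim.

Choose $\theta\in J$ with $\int_0^\infty\delta^2d\tau\le C\rho^2$. Along this
ray a flat section $v$ satisfies $\partial_\tau\log|v|\ge\lambda_{\min}$.
Normalize the framing by \ref{A:norm} and integrate \eqref{eq:least}. At
$\tau=0$ we obtain
\[
 \log|g_\theta v_\chi|\le C\tau_0+C\rho\sqrt{\tau_0}
 +C\rho^C\mathrm e^{-\tau_0/e}\le C\rho\sqrt{\log\rho}.
\]
Hence the recessive solutions are controlled, for $\theta$ in any fixed
bounded interval.

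\emph{4. Frames.} We deduce that, after changing the framing by an element of
$H_\der$, every coset $g_\theta V_\theta$ in a fixed bounded interval has a
controlled element. We argue by induction on the semisimple rank of $G$. If
$H=G$, all characters are dominant and the assertion is clear.

Otherwise let $A\zeta^{-l}$ be the leading noncentral term of $Q$. Put
$H'=Z_G(A)$, and let $V'_\theta\subset V_\theta$ be defined by this term
alone. Choose non-Stokes directions $\theta_j=\theta_0+j\pi e/l$. On
$[\theta_j,\theta_{j+1}]$ each root outside $H'$ changes sign exactly once.
So the top level of the Stokes structure splits there \cite{Mal83}:
\[
 g_\theta\in G_jk_\theta V_\theta\quad(\theta_j\le\theta\le\theta_{j+1}),
 \qquad G_{j+1}\in G_jV'_{\theta_{j+1}} .
\]
Here $G_j\in G$, and the $k_\theta\in H'_\der$ are frames of a Stokes
structure for $H'$.

Let $\chi$ run over generators of the monoid of characters of $H'$ dominant
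at $\theta_j$. Then $-\chi$ is dominant at $\theta_{j+1}$, so all the vectors
$G_jv_{\pm\chi}$ are controlled. The tuple $(v_{\pm\chi})_\chi$ has stabilizer
$H'_\der$. Its moment map vanishes, so its orbit is closed by the Kempf--Ness
theorem. A locally bounded semialgebraic function on a closed set has
polynomial growth. Hence $G_0k$ is controlled for some $k\in H'_\der$. Replace
$G_j$ by $G_jk$ and $k_\theta$ by $k^{-1}k_\theta$.

The unipotent groups $V'_{\theta_j}$ act freely on the tuple
$(v_{\pm\chi})_\chi$, and orbits of unipotent groups are closed. So the
transitions $G_j^{-1}G_{j+1}$, and with them all the $G_j$, are successively
controlled. It follows that $k_\theta v_\chi$ is controlled whenever
$\chi\in X^*(H)$ is dominant for $P_\theta$. A character that is dominant for
$P_\theta\cap H'$ becomes dominant for $P_\theta$ after adding a character of
$H'$, and such a character is trivial on $k_\theta$. The induction hypothesis
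therefore applies to the frames $k_\theta$ in $H'$.

The transitions between the frames, and the formal monodromies, are now
controlled as well. The coordinates of $x$ are regular functions of these
quantities and of the monodromy.
\end{proof}

\section{Unitary deformations and comparison maps}\label{sec:families}

The data are arbitrary from now on. Choose cocharacters $\xi_p$ of
$T\cap G_\der$, fixed by $n_p$ and strictly dominant for $B_{H_p}$, such that
\begin{equation}\label{eq:xi}
 \sum_p\kappa(\xi_p,\lambda_p)\ne0\qquad\text{for every test tuple.}
\end{equation}
Dominance defines a nonempty open cone, as it holds for the sum of the
positive coroots of $H_p$. Each condition \eqref{eq:xi} removes a proper
hyperplane, as one sees by taking $\xi=\lambda$. So the choice is possible.

For $t\ne1$ near $1$, the elements $n_p\xi_p(t)$ are regular generic. Indeed,
their centralizers are $L_p\cap Z_{H_p}(\xi_p)=T^{n_p}$, and
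$\prod_p\delta_{\lambda_p}(\xi_p(t))$ is a nonzero power of $t$.

Let $\cZ\subset\bR\times\C^*$ be the closed locus where the semisimple part of
$m_p$ is conjugate to $n_p\xi_p(t)$ for all $p$. Put $\cX=\cZ\sslash\bG$. We
write $X_s$ for the fiber at $t=\mathrm e^{is}$, and $\cX_I$ for the part over
a real interval $I$. Then $\MB$ is closed in $X_0$. Fix a small
$\varepsilon>0$.

\subsection{A simultaneous resolution}

\begin{lemma}\label{lem:resolution}
Near $t=1$ there is a smooth family of orbifolds $\cY$ with a projective map
$\pi:\cY\to\cX$ of coarse spaces, which is an isomorphism for $t\ne1$. Let $d$
be its relative dimension. Let $M$ be an irreducible component of $\MB$ that
contains a stable point. Then $\dim M=d-2c$ for some $c\ge0$, and $\IC_M(-c)$
is a direct summand of $R\pi_*\Q_{Y_0}[d]$ as a complex of mixed Hodge modules.
\end{lemma}

\begin{proof}
Let $\widetilde\cZ$ be the pullback to $\cZ$ of the product of the maps
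\begin{equation}\label{eq:springer}
 H\times^{T^nU_H}\bigl(n\xi(t)U_H\bigr)\longrightarrow H^\partial .
\end{equation}
The source is closed in $H/B_H\times H^\partial$, so $\widetilde\cZ\to\cZ$ is
projective. Linearize by the ample bundle on $\prod H_p/B_{H_p}$ attached to a
multiple of the characters $\kappa(\xi_p,\cdot)$. Let $\cY$ be the GIT
quotient, which is projective over $\cX$.

A noncentral torus fixing a semistable point would give a test tuple, as in
Lemma~\ref{lem:stable}, on which the linearization has weight zero. This
contradicts \eqref{eq:xi}. So all semistable points are stable. The cokernel
of the differential of \eqref{eq:springer} is dual to the infinitesimal
stabilizer of the monodromy and the flag. With the moment map property of
$\bR$, this shows that the fiber product is transverse modulo the center at
stable points. Hence the family $\cY$ is smooth. For $t\ne1$ the map
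\eqref{eq:springer} is an isomorphism onto the conjugacy class.

For $t$ near $1$ the source of \eqref{eq:springer} equals
$H\times^{T^nU_L}(n\xi(t)U_L)$. At $t=1$ it is thus locally a disjoint union of
Springer resolutions for $L^0$. Over a stable point of $X_0$ every flag is
stable, and the formal monodromy map is smooth modulo the center. So over the
stable locus, $\pi$ is a finite quotient of a smooth pullback of these
resolutions.

Springer resolutions are semismall, and every orbit is relevant \cite{BM83}.
Therefore $M$ has dimension $d-2c$, where $c$ is the dimension of the fiber
over its general point. The sum of the components of that fiber spans a
constant summand $\Q(-c)$ of $R^{2c}\pi_*\Q$ on a dense open subset of $M$. The
decomposition theorem \cite{Sai90} gives the last assertion.
\end{proof}

\subsection{Continuity of the correspondence}

For real $s$ the element $\xi(\mathrm e^{is})$ is unitary, so $b$ does not
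change. Theorem~\ref{thm:nah} attaches a harmonic bundle of type $(Q,b)$ to
each point of $\cX_{[0,\varepsilon]}$. This defines a map
$h:\cX_{[0,\varepsilon]}\to\cA$. For $0<s\le\varepsilon$ the weights stay in
one facet and one chamber. The Dolbeault partner of $X_s$ is then a fixed
variety $Y_{\rm Dol}$, with a fixed Hitchin map.

\begin{proposition}\label{prop:bounded}
The map $h$ is bounded on compact subsets of $\cX_{[0,\varepsilon]}$.
\end{proposition}

\begin{proof}
\emph{Idea.} If the harmonic metric is at distance $R$ from a reference
metric, then $\rho$ is of order at most $\sqrt R$. Proposition~\ref{prop:size}
then bounds $R$ by a smaller power of itself.

\emph{1. A bounded representative.} We may take the compact set to be
semialgebraic. By Kempf--Ness theory, a bounded open semialgebraic set
$\cZ_1\subset\cZ$ meets every closed orbit over it, and hence every orbit over
it. The function
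$x\mapsto\inf\{|\gamma|:\gamma\in\bG,\ \gamma x\in\cZ_1\}$ is semialgebraic and
locally bounded, so it has polynomial growth.

Fix a harmonic bundle over the compact set. Let $S$ be the minimum of
$\log(2+|x|)$ over its representatives $x$ with unitary frame at $o$. There is
then a representative $x_1\in\cZ_1$ whose frame at $o$ is at distance at most
$CS$ from a unitary frame.

\emph{2. A reference metric.} The map \eqref{eq:springer} is proper. After a
bounded change of framing, the formal monodromy of $x_1$ is therefore
$n\exp(2\pi X)$, with $X\in\frac{is}{2\pi}\xi+\Lie U_L$ bounded. Let $\lambda$
be the sum of the positive coroots of $H$. On each of finitely many sectors
declare the frame
\[
 g_\theta\exp(-\theta X)\exp(-f)\,(2+\tau)^\lambda
\]
to be unitary, where $g_\theta$ is a bounded flat frame on the sector. The
overlaps can be chosen to avoid the Stokes directions. On them the metrics
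agree up to $O(\exp(-\epsilon\mathrm e^{\tau/e}))$, with all derivatives. Patch
them, and extend over $C_0$ with bounded derivatives so that the frame of $x_1$
at $o$ is unitary. Call this metric $w$.

In the displayed frame the connection form is
\[
 -df+\frac{\lambda\,d\tau}{2+\tau}
 -\Bigl(\frac{is}{2\pi}\xi+O(\tau^{-2})\Bigr)d\theta .
\]
The error term and its adjoint lie in $\Lie L$, so they commute with $df$. Hence
the tension $\mathsf t$ of $w$ is $O((2+\tau)^{-2})$, and $\Theta_w+df$ is
bounded in $L^2$ on the ends. These bounds are uniform.

\emph{3. Comparison.} Let $\mathsf d$ be the distance in $G/K$ between the
harmonic metric and $w$, and let $R=1+\max_{C_0}\mathsf d$. Nonpositive
curvature gives \cite{SY79}
\[
 \Delta\mathsf d\ge-|\mathsf t|,\qquad
 \tfrac12\Delta\mathsf d^2\ge|\Theta-\Theta_w|^2-\mathsf d\,|\mathsf t| ,
\]
where unitary frames are identified along geodesics. By
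Theorem~\ref{thm:asymptotics}(ii), $\mathsf d=O(\log\tau)$. On an end, the
function $\mathsf d-C\log(2+\tau)$ is subharmonic and $o(\tau)$, so it is at
most $R$.

Integrate the second inequality against cutoffs $\chi(\tau/\tau_1)$ and let
$\tau_1\to\infty$. This gives $\int|\Theta-\Theta_w|^2\le CR$, and hence
$\rho\le C\sqrt R$. By Proposition~\ref{prop:size}, $S\le CR^{2/3}$, and
$\mathsf d$ is $C\sqrt R$-Lipschitz on $C_0$. Since $\mathsf d(o)\le CS$, we
conclude that $R\le CR^{2/3}$. Thus $R$, $\rho$ and $h$ are bounded.
\end{proof}

\begin{theorem}\label{thm:homeo}
The map $h:\cX_{[0,\varepsilon]}\to\cA$ is continuous and proper. The bijections
$\Psi:\MD\to\MB$ and $Y_{\rm Dol}\times(0,\varepsilon]\to\cX_{(0,\varepsilon]}$
are homeomorphisms.
\end{theorem}

\begin{proof}
Let $x_i\in X_{s_i}$ be a sequence with $s_i\to s$ and $h(x_i)$ bounded. The
Higgs fields are then bounded on compact sets. Along a subsequence the harmonic
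bundles converge smoothly on compact subsets of $C\setminus D$; see the first
part of the proof of \cite[Proposition~A.6]{Su26}. By
Theorem~\ref{thm:asymptotics}(i) the limit has type $(Q,b)$.

The monodromies converge. By \ref{A:line}, every limit of recessive lines is
recessive for the limit bundle, so the Stokes flags converge too. Thus $x_i$
converges to the point $x\in X_s$ of the limit bundle, and $h(x_i)\to h(x)$.
Together with Proposition~\ref{prop:bounded}, this proves that $h$ is continuous
and proper.

Suppose moreover that all $s_i$ are zero, or that $s>0$. Then
Lemma~\ref{lem:prolong} applies. The Higgs fields have bounded pole order, so
they converge in the frames of that lemma by Cauchy's formula. Hence the
Dolbeault points converge. The inverses of both bijections are therefore
continuous. They are proper because they commute with $h$ and $s$, so they are
homeomorphisms.
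\end{proof}

\subsection{Transport of the two filtrations}

\begin{proposition}\label{prop:transport}
There is an isomorphism $R(h\pi)_*\Q_{Y_0}\cong Rh_*\Q_{X_\varepsilon}$ on $\cA$.
The induced isomorphism $H^*(Y_0)\cong H^*(X_\varepsilon)$ identifies the weight
filtrations.
\end{proposition}

\begin{proof}
For $0<\delta\le\varepsilon$, let $F_\delta$ be the direct image of $\Q$ under the
proper map $h\pi:\cY_{[0,\delta]}\to\cA$. The source is an orbifold with boundary,
so deleting $Y_0$ does not change the cohomology of its open subsets. By
Theorem~\ref{thm:homeo}, what remains is $Y_{\rm Dol}\times(0,\delta]$ as a space
over $\cA$. Hence the restrictions $F_\varepsilon\to F_\delta$ and
$F_\varepsilon\to Rh_*\Q_{X_\varepsilon}$ are isomorphisms. On stalks, proper base
change and the limit $\delta\to0$ show that $F_\varepsilon\to R(h\pi)_*\Q_{Y_0}$ is
an isomorphism as well.

The resulting map $H^*(X_\varepsilon)\to H^*(Y_0)$ is Poincar\'e dual to the
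specialization map $H_c^*(Y_0)\to H_c^*(X_\varepsilon)$ of the algebraic family
$t:\cY\to\C^*$. So $Rt_!\Q$ has no vanishing cycles at $t=1$. Near this point its
cohomology sheaves underlie variations of mixed Hodge structure \cite{Sai90}, and
their weight filtrations are flat. Duality gives the assertion for $H^*$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

We first treat regular generic data, then components that contain a stable point,
and finally all components.

\begin{theorem}\label{thm:generic}
For regular generic data, \eqref{eq:PW} holds.
\end{theorem}

\begin{proof}
Let $M$ be a connected component of the hyperk\"ahler orbifold of
Theorem~\ref{thm:nah}(iii). The function $\rho$ is gauge invariant, and it is
finite and Lipschitz for the $L^2$ metric on the affine space of connections.
Lifting paths horizontally gives $\rho\le C(1+r)$ on $M$.
Proposition~\ref{prop:size} now gives hypotheses (i) and (ii) of
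Theorem~\ref{thm:C}. Since $h$ is proper, (i) also shows that the metric is
complete. Hypothesis (iii) is Theorem~\ref{thm:chl}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The map $\Psi$ is a homeomorphism by Theorem~\ref{thm:homeo}. It matches
irreducible components, since these are the closures of the connected components of
the set of manifold points. It also matches their intersection complexes. Fix a
component $M$ of $\MB$.

\emph{Components with a stable point.} In this case $Y_0$ and $X_\varepsilon$ are
nonempty, so $d$ and $\dim M=d-2c$ are even. By Theorem~\ref{thm:generic} and
Proposition~\ref{prop:transport}, we have $P_k=W_{2k}=W_{2k+1}$ on $H^*(Y_0)$, where
$P_\bullet$ is defined by $R(h\pi)_*\Q[d/2]$.

By Lemma~\ref{lem:resolution}, $\IH^j(M)(-c)$ is a summand of $H^{j+2c}(Y_0)$. The
projector comes from a morphism of complexes of mixed Hodge modules on $X_0$. It
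therefore preserves $W_\bullet$, and after applying $Rh_*$ it preserves $P_\bullet$.
On the summand, $P_{k+c}$ induces $P_k\IH^j(M)$ and $W_{w+2c}$ induces
$W_w\IH^j(M)$. This proves \eqref{eq:PW} for $M$.

\emph{Descent from a Levi subgroup.} For a point with closed orbit, let $S$ be a
maximal torus of its stabilizer. There are finitely many such tori up to conjugacy.
The locus fixed by $S$ parametrizes Stokes local systems for the Levi subgroup
$G'=Z_G(S)$. Their irregular types are conjugates of the $Q_p$, and their formal
monodromies lie in a closed finite union of classes. The given point is stable for
$G'$. By Luna's theorem \cite{Lun75}, each of the resulting $G'$-character varieties
is finite over $\MB$.

It follows that there is a finite surjection $\iota:M'\to M$, where $M'$ is a
component of a $G'$-character variety and contains a stable point. In particular
$\dim M$ is even. Extension of the structure group preserves harmonic metrics. So
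$h\iota$ is the Hitchin map of $M'$ followed by a finite map of Hitchin bases. Finite
direct images are perverse exact, so $h\iota$ defines the same perverse filtration on
$\IH^*(M')$. Finally, $\IC_M$ is a direct summand of $\iota_*\IC_{M'}$ as a Hodge
module. Thus \eqref{eq:PW} for $M'$ implies \eqref{eq:PW} for $M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
By Theorem~\ref{thm:chl}, $H^*(X_\varepsilon)$ is Hodge--Tate. So is $H^*(Y_0)$, which
lies in the same variation, and so are the summands used above. The Lefschetz
isomorphisms are those of relative hard Lefschetz, read through \eqref{eq:PW}. For a
rationally smooth variety, $\IH^*=H^*$ compatibly with both filtrations.
\end{proof}

\begin{thebibliography}{GKMS18}

\bibitem[BB04]{BB04} O.~Biquard and P.~Boalch, \emph{Wild non-abelian Hodge theory on
curves}, Compos. Math. \textbf{140} (2004), 179--204.

\bibitem[BM83]{BM83} W.~Borho and R.~MacPherson, \emph{Partial resolutions of nilpotent
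varieties}, Ast\'erisque \textbf{101--102} (1983), 23--74.

\bibitem[Boa14]{Boa14} P.~Boalch, \emph{Geometry and braiding of Stokes data; fission
and wild character varieties}, Ann. of Math. (2) \textbf{179} (2014), 301--365.

\bibitem[BY15]{BY15} P.~Boalch and D.~Yamakawa, \emph{Twisted wild character
varieties}, arXiv:1512.08091.

\bibitem[dCHM12]{dCHM12} M.~A.~de~Cataldo, T.~Hausel and L.~Migliorini, \emph{Topology
of Hitchin systems and Hodge theory of character varieties: the case $A_1$}, Ann. of
Math. (2) \textbf{175} (2012), 1329--1407.

\bibitem[dCM10]{dCM10} M.~A.~de~Cataldo and L.~Migliorini, \emph{The perverse filtration
and the Lefschetz hyperplane theorem}, Ann. of Math. (2) \textbf{171} (2010),
2089--2113.

\bibitem[dCMa20]{dCMa20} M.~A.~de~Cataldo and D.~Maulik, \emph{The perverse filtration
for the Hitchin fibration is locally constant}, Pure Appl. Math. Q. \textbf{16} (2020),
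1441--1464.

\bibitem[Del71]{Del71} P.~Deligne, \emph{Th\'eorie de Hodge.~II}, Publ. Math. IH\'ES
\textbf{40} (1971), 5--57.

\bibitem[Deo85]{Deo85} V.~V.~Deodhar, \emph{On some geometric aspects of Bruhat
orderings.~I}, Invent. Math. \textbf{79} (1985), 499--511.

\bibitem[DF83]{DF83} H.~Donnelly and C.~Fefferman, \emph{$L^2$-cohomology and index
theorem for the Bergman metric}, Ann. of Math. (2) \textbf{118} (1983), 593--618.

\bibitem[FHZ26]{FHZ26} A.~Fernandez Herrero and S.~Zhang, \emph{Meromorphic Hodge moduli
spaces for reductive groups in arbitrary characteristic}, Michigan Math. J. (2026);
arXiv:2307.16755.

\bibitem[FM22]{FM22} C.~Felisetti and M.~Mauri, \emph{$P=W$ conjectures for character
varieties with symplectic resolution}, J. \'Ec. polytech. Math. \textbf{9} (2022),
853--905.

\bibitem[Fu]{Fu} Fu, \emph{The $PI=WI$ conjecture for connected complex reductive
groups}, as cited in P.~Huang and T.~Su, arXiv:2612.03158.

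\bibitem[GHJW97]{GHJW97} K.~Guruprasad, J.~Huebschmann, L.~Jeffrey and A.~Weinstein,
\emph{Group systems, groupoids, and moduli spaces of parabolic bundles}, Duke Math. J.
\textbf{89} (1997), 377--412.

\bibitem[GKMS18]{GKMS18} F.~Galaz-Garc\'{\i}a, M.~Kell, A.~Mondino and G.~Sosa, \emph{On
quotients of spaces with Ricci curvature bounded below}, J. Funct. Anal. \textbf{275}
(2018), 1368--1446.

\bibitem[Gro91]{Gro91} M.~Gromov, \emph{K\"ahler hyperbolicity and $L_2$-Hodge theory},
J. Differential Geom. \textbf{33} (1991), 263--292.

\bibitem[HMMS]{HMMS} T.~Hausel, A.~Mellit, A.~Minets and O.~Schiffmann, \emph{$P=W$ via
$\mathcal H_2$}, arXiv:2209.05429.

\bibitem[HMW19]{HMW19} T.~Hausel, M.~Mereb and M.~L.~Wong, \emph{Arithmetic and
representation theory of wild character varieties}, J. Eur. Math. Soc. \textbf{21}
(2019), 2995--3052.

\bibitem[HS23]{HS23} P.~Huang and H.~Sun, \emph{Meromorphic parahoric Higgs torsors and
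filtered Stokes $G$-local systems on curves}, Adv. Math. \textbf{429} (2023).

\bibitem[HS24]{HS24} P.~Huang and H.~Sun, \emph{Filtered Stokes $G$-local systems in
nonabelian Hodge theory on curves}, arXiv:2404.13553.

\bibitem[Kre09]{Kre09} A.~Kresch, \emph{On the geometry of Deligne--Mumford stacks},
Proc. Sympos. Pure Math. \textbf{80}, Part~1 (2009), 259--271.

\bibitem[LS84]{LS84} P.~Li and R.~Schoen, \emph{$L^p$ and mean value properties of
subharmonic functions on Riemannian manifolds}, Acta Math. \textbf{153} (1984),
279--301.

\bibitem[Lun75]{Lun75} D.~Luna, \emph{Adh\'erences d'orbite et invariants}, Invent. Math.
\textbf{29} (1975), 231--238.

\bibitem[Mal83]{Mal83} B.~Malgrange, \emph{La classification des connexions
irr\'eguli\`eres \`a une variable}, Progr. Math. \textbf{37}, Birkh\"auser, 1983,
381--399.

\bibitem[Mel25]{Mel25} A.~Mellit, \emph{Toric stratifications of character varieties},
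Publ. Math. IH\'ES \textbf{142} (2025), 153--240.

\bibitem[Moc11]{Moc11} T.~Mochizuki, \emph{Wild harmonic bundles and wild pure twistor
$D$-modules}, Ast\'erisque \textbf{340} (2011).

\bibitem[Moc21]{Moc21} T.~Mochizuki, \emph{Good wild harmonic bundles and good filtered
Higgs bundles}, SIGMA \textbf{17} (2021), 068.

\bibitem[MS24]{MS24} D.~Maulik and J.~Shen, \emph{The $P=W$ conjecture for
$\mathrm{GL}_n$}, Ann. of Math. (2) \textbf{200} (2024), 529--556.

\bibitem[MSY25]{MSY25} D.~Maulik, J.~Shen and Q.~Yin, \emph{Perverse filtrations and
Fourier transforms}, Acta Math. \textbf{234} (2025), 1--69.

\bibitem[Sab99]{Sab99} C.~Sabbah, \emph{Harmonic metrics and connections with irregular
singularities}, Ann. Inst. Fourier \textbf{49} (1999), 1265--1291.

\bibitem[Sai90]{Sai90} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci.
\textbf{26} (1990), 221--333.

\bibitem[Ste68]{Ste68} R.~Steinberg, \emph{Endomorphisms of linear algebraic groups},
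Mem. Amer. Math. Soc. \textbf{80} (1968).

\bibitem[Su26]{Su26} T.~Su, \emph{The $P=W$ conjecture for reductive groups},
arXiv:2611.39492.

\bibitem[SY79]{SY79} R.~Schoen and S.-T.~Yau, \emph{Compact group actions and the
topology of manifolds with non-positive curvature}, Topology \textbf{18} (1979),
361--380.

\bibitem[Sza21]{Sza21} S.~Szab\'o, \emph{Perversity equals weight for Painlev\'e spaces},
Adv. Math. \textbf{383} (2021).

\end{thebibliography}
\end{document}
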